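\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Energy and pairing of quantum Hall skyrmions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The energy of one charge added to a filled Landau level is determined for small Zeeman energy $g$
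and the full many-body Coulomb Hamiltonian. The $(g|\log g|)^{1/3}$ law of Sondhi, Karlhede, Kivelson
and Rezayi is proved with the sharp constant, and two like charges are shown to bind. The problem is
reduced to maps into the sphere by an operator inequality of Bogomolny type and a penalization of the mean spin.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We study charged excitations of the quantum Hall ferromagnet, that is, of planar electrons with spin
which fill the lowest Landau level once and repel each other by the Coulomb force. In
Theorem~\ref{thm:main} we find the asymptotics of their energy as the Zeeman energy $g>0$ tends to zero.

We first describe the model. Lengths are measured in units of $\sqrt2\,\ell_B$ and energies in units of
$e^2/\epsilon\ell_B$, where $\ell_B$ is the magnetic length. Integrals, convolutions and $L^p$-norms on
$\C=\R^2$ refer to Lebesgue measure \emph{divided by $\pi$}. The lowest Landau level is the space
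$\mathfrak h=\ell^2(\N_0)$ with basis $(e_n)$, lowering operator $\mathsf ae_n=\sqrt n\,e_{n-1}$ and
magnetic translations $T_z=\exp(z\mathsf a^*-\bar z\mathsf a)$ for $z\in\C$. Let $\psi_s(f)$ annihilate an
electron with orbital $f\in\mathfrak h$ and spin $s\in\{\up,\dn\}$, and put $\psi_{ns}=\psi_s(e_n)$. We work in
the Fock space generated by the filled and polarized level $\Omega$, which satisfies
$\psi_{n\up}^*\Omega=\psi_{n\dn}\Omega=0$ for all $n$. For a bounded operator $A$ on $\mathfrak h$ we set
\[
\rho(A)=\sum_{i,j}\la e_i,Ae_j\ra\big(\psi_{j\up}\psi_{i\up}^*-\psi_{i\dn}^*\psi_{j\dn}\big),\qquad
\rho_q=\rho(T_q),\qquad \cK=\sum_n\psi_{n\dn}^*\psi_{n\dn}.
\]
Then $\cK$ counts the reversed spins, $\rho(1)$ is the total charge relative to $\Omega$, and
$e^{-|q|^2/2}\rho_q$ is the Fourier transform of the charge density. The Hamiltonian is given by
\begin{equation}\label{eq:H}
H_g=H+g\cK,\qquad H=\frac1{\sqrt8}\int\frac{e^{-|q|^2}}{|q|}\,\rho_q^*\rho_q\,dq .
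\end{equation}
For an integer $Q$, let $\cD_Q$ be the set of unit vectors $\Psi$ in the domain of $\cK$ with
$\rho(1)\Psi=Q\Psi$. We write $\la O\ra=\la\Psi,O\Psi\ra$, understood as a quadratic form. Since
$\|\rho_q\Psi\|\le\|(2\cK+Q)\Psi\|$, we can define
\[
E_Q(g)=\inf\{\la H_g\ra\,|\,\Psi\in\cD_Q\}.
\]
The exchange $\psi_{n\up}\leftrightarrow\psi_{n\dn}^*$ preserves $H$ and yields $E_{-Q}(g)=E_Q(g)+gQ$, so we only
consider $Q\ge1$. We put
\[
\ep_0=\sqrt{\pi/32},\qquad \kappa=\tfrac3{32}(3\pi^4)^{1/3}=0.622\ldots .
\]
A hole without reversed spins has the energy $2\ep_0$.

Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR} proposed that for small $g$ the cheapest charges are
large spin textures, called skyrmions. From an effective sigma model they derived the law \eqref{eq:law}
below; the constant was corrected to $0.622$ in \cite[eq.~(4)]{LLKS}. The binding of skyrmions in pairs
was predicted in \cite{LLKS} and \cite{NK}. Our main result establishes these predictions for the
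Hamiltonian \eqref{eq:H} itself.

\begin{theorem}\label{thm:main}
The following assertions hold as $g\to0^+$.
\begin{enumerate}
\item The energy of one charge satisfies
\begin{equation}\label{eq:law}
E_1(g)=\ep_0+(\kappa+o(1))\,(g|\log g|)^{1/3}.
\end{equation}
\item All states in $\cD_1$ with $\la H_g\ra\le E_1(g)+o\big((g|\log g|)^{1/3}\big)$ fulfill
\[\la\cK\ra=\big(\tfrac\kappa3+o(1)\big)\,g^{-2/3}|\log g|^{1/3}.\]
\item For each $Q\ge2$ there is a constant $C_Q>0$ such that
\[C_Q^{-1}g^{1/3}\le E_Q(g)-Q\ep_0\le C_Q\,g^{1/3}.\]
\end{enumerate}
In particular, $E_2(g)<2E_1(g)$ for all sufficiently small $g>0$.
\end{theorem}

The derivation of \eqref{eq:law} in \cite{SKKR} and \cite{LKS} assumes the sigma model and uses a matched
ansatz within it. Hartree--Fock states were introduced by Fertig, Brey, C\^ot\'e and MacDonald \cite{FBCM}.
They give upper bounds, and they were compared with the sigma model and with exact diagonalization in
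\cite{APFGM}. Exact charged eigenstates are known for contact interactions, see \cite{MFB} and, for ideal
Chern bands, the recent paper \cite{GK}. For the Coulomb Hamiltonian we know of no published lower bound that
detects the term $(g|\log g|)^{1/3}$. A related logarithm was treated rigorously for classical skyrmions in
thin films by Bernand-Mantel, Muratov and Simon \cite{BMS}, and we use their rigidity theorem.

Several older ideas enter the proof. Our decomposition of $H$ is an analogue of the formula of Fefferman and
de la Llave \cite{FL}, and it is combined with the integrality of particle numbers as in Yamada's inequality
\cite{Ya}. We reduce fluctuations by conditioning on a measurement, compare \cite{BH}. The measurements are
organized by a Ginzburg--Landau type penalty, a standard device for maps into spheres, see e.g.\ \cite{Sh}.
We note that we neither determine the sharp constants for $Q\ge2$ nor give an explicit threshold for the pairing.

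\section{The Bogomolny inequality}\label{sec:bog}
In this section we show that $H\ge Q\ep_0$ on $\cD_Q$, with remainder terms on which the rest of the paper
depends. The letter $C$ denotes positive constants that are independent of $g$ and of the state.

We write $A_z=T_zAT_z^*$. Let $\mathsf h_n(z)$ and $\mathsf d_n(z)$ be the projections onto the states in which the
orbital $T_ze_n$ is empty and doubly occupied, respectively. The operators
\[
\nu_n(z)=\rho\big(|e_n\ra\la e_n|_z\big)=\mathsf h_n(z)-\mathsf d_n(z),\qquad N_k(z)=\sum_{n<k}\nu_n(z)
\]
commute for fixed $z$. The charge $N_k$ is an integer and $N_{k+1}-N_k=\nu_k$ takes the values $0,\pm1$. Hence,
\begin{equation}\label{eq:int}
N_k(N_k-1)\ge0,\qquad N_kN_{k+1}\ge0,\qquad \nu_k^2\ge N_k-N_kN_{k+1}.
\end{equation}
For $\Psi\in\cD_Q$ and $a>0$ we abbreviate
\[
K=\la\cK\ra,\qquad \delta=\la H\ra-Q\ep_0,\qquad w(a)=\int e^{-a|q|^2}\|\rho_q\Psi\|^2\,dq .
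\]
The function $w$ is continuous and decreasing. With $F(a)=(8\pi(a-1))^{-1/2}$ we have
\begin{equation}\label{eq:F}
\la H\ra=\int_1^\infty F(a)w(a)\,da,\qquad \ep_0=\int_1^\infty F(a)a^{-2}\,da .
\end{equation}
The completeness relation $\int A_z\,dz=\tr A$ yields
\begin{equation}\label{eq:sum}
\int\la\nu_n(z)\ra\,dz=Q,\qquad \int\la\nu_n(z)^2\ra\,dz\le2K+Q .
\end{equation}
If the matrix of $A$ decays rapidly and $\hat A(q)=\tr(T_q^*A)$, then
$A_z=\int\hat A(q)e^{z\bar q-\bar zq}\,T_q\,dq$. Plancherel's theorem thus gives
\begin{equation}\label{eq:plan}
\int\|\rho(A_z)\Psi\|^2\,dz=\int|\hat A(q)|^2\,\|\rho_q\Psi\|^2\,dq .
\end{equation}

\begin{lemma}\label{lem:bog}
Let $\Psi\in\cD_Q$, $b,c\ge2$ and $t=\frac{c-1}{c+1}$. Then $\delta\ge0$ and
\begin{gather}
\int_b^\infty F(a)w(a)\,da\le\delta+Qb^{-3/2},\label{eq:long}\\
\int_{1/b}^b\sqrt a\,w(a)\,da\ge Q\sqrt b,\label{eq:low}\\
\sum_{k\ge1}t^k\int\la N_k(N_k-1)+N_kN_{k+1}\ra\,dz\le C\delta c^{5/2}.\label{eq:rem}
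\end{gather}
In particular, $\int\la\mathsf d_0\ra\,dz\le C\delta$. If $Q=1$, we also have
\begin{equation}\label{eq:w}
w(a)\le
\begin{cases}
C\min\{a^{-2}+\delta a^{-5/2},\,(K+1)a^{-1}\},&0<a\le1,\\
C(a^{-2}+\delta a^{-1/2}),&a\ge1.
\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
1) Let $x=|q|^2$. For $A=|e_k\ra\la e_k|$ one has $\hat A=L_k(x)e^{-x/2}$ with the Laguerre polynomial $L_k$.
Therefore $N_k$ corresponds to $\Lambda_k=\sum_{n<k}L_n=L^{(1)}_{k-1}$. For $c>1$ we put
\[
t=\frac{c-1}{c+1},\qquad Y(a)=\frac{a+a^{-1}}2,\qquad \Delta=2a(c-Y(a))=c^2-1-(a-c)^2 .
\]
Integrals involving $\Delta$ are taken over the interval where $\Delta>0$. With $s=\sqrt{c^2-1}$, the Hardy--Hille
formula \cite[(5.1.15)]{Sz} and Poisson's integral for the Bessel functions read
\begin{align*}
\sum_{k\ge0}t^kL_k^2e^{-x}&=\frac{c+1}2e^{-cx}I_0(sx)=\frac{c+1}{2\pi}\int\frac{e^{-ax}}{\sqrt\Delta}\,da,\\
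\sum_{k\ge1}\frac{t^k}k\Lambda_k^2e^{-x}&=\frac s{2x}e^{-cx}I_1(sx)=\frac1{2\pi}\int\sqrt\Delta\,e^{-ax}\,da .
\end{align*}
We apply $t\partial_t=\frac12(c^2-1)\partial_c$ to the second line and use
$2\Lambda_k\Lambda_{k+1}=\Lambda_k^2+\Lambda_{k+1}^2-L_k^2$. It follows that
\begin{align*}
\sum_{k\ge1}t^k\Lambda_k^2e^{-x}&=\frac{c^2-1}{4\pi}\int\frac{ae^{-ax}}{\sqrt\Delta}\,da,\\
\sum_{k\ge1}t^k\Lambda_k\Lambda_{k+1}e^{-x}&=\frac{c+1}{4\pi}\int\frac{(ca-1)e^{-ax}}{\sqrt\Delta}\,da .
\end{align*}
Set $v(a)=w(a)-Qa^{-2}$. Note that $\int a^{-1}\Delta^{-1/2}da=\pi$, $\int a^{-2}\Delta^{-1/2}da=\pi c$ and
$\sum_kkt^k=(c^2-1)/4$. From \eqref{eq:sum} and \eqref{eq:plan} we thus obtain
\begin{align}
\mathcal A(c):=\int\frac{a\,v(a)}{\sqrt\Delta}\,da&=\frac{4\pi}{c^2-1}\sum_{k\ge1}t^k\int\la N_k(N_k-1)\ra\,dz,\label{eq:A}\\
\mathcal B(c):=\int\frac{(ca-1)v(a)}{\sqrt\Delta}\,da&=\frac{4\pi}{c+1}\sum_{k\ge1}t^k\int\la N_kN_{k+1}\ra\,dz,\label{eq:B}\\
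\int\frac{w(a)}{\sqrt\Delta}\,da&\le\pi(2K+Q).\label{eq:C}
\end{align}
The functions $\mathcal A$ and $\mathcal B$ are nonnegative by \eqref{eq:int}.

\smallskip

2) We recover $v$ by Abel inversion. For $b>1$, Fubini's theorem gives
\begin{align*}
p(b)&:=\frac{\sqrt2}\pi\int_1^{Y(b)}\frac{\mathcal A(c)\,dc}{\sqrt{Y(b)-c}}=\int_{1/b}^b\sqrt a\,v(a)\,da,\\
r(b)&:=\frac{\sqrt2}\pi\int_1^{Y(b)}\frac{\mathcal B(c)\,dc}{\sqrt{Y(b)-c}}
 =\int_{1/b}^b\Big(a\,\frac{Y(a)+Y(b)}2-1\Big)\frac{v(a)}{\sqrt a}\,da .
\end{align*}
Both functions are nonnegative, and $p\ge0$ implies \eqref{eq:low}. Differentiating, we find
\begin{align*}
bp'(b)&=b^{3/2}v(b)+b^{-3/2}v(1/b),\\
r'(b)/Y'(b)&=b^{3/2}v(b)-b^{-3/2}v(1/b)+\tfrac12p(b).
\end{align*}
The sum of these equations says that $v=\frac12(p/\sqrt b)'+\omega r'$ for the decreasing function
$\omega(b)=\sqrt b/(b^2-1)$. Since $r(b)=O((b-1)^2)$ as $b\to1$, an integration by parts leads to
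\[
V(b):=\int_1^bv\,da\ge\frac{p(b)}{2\sqrt b}+\omega(b)r(b)\ge0 .
\]
As $F$ is decreasing, we infer
\[
\int_1^bFv\,da=F(b)V(b)+\int_1^b|F'|V\,da\ge0 .
\]
In view of \eqref{eq:F}, this shows $\delta\ge0$ and \eqref{eq:long}. Letting $b\to\infty$, we also get
\[
C\delta\ge\int_1^\infty\big(b^{-2}p(b)+b^{-3}r(b)\big)\,db
\ge C^{-1}\int_1^\infty\big(c^{-3/2}\mathcal A(c)+c^{-5/2}\mathcal B(c)\big)\,dc,
\]
where we kept only the range $2c<b<4c$ in the double integrals. The sums in \eqref{eq:A} and \eqref{eq:B} increase
with $c$. Restricting the last integral to a dyadic interval, we arrive at \eqref{eq:rem}. The bound for $\mathsf d_0$
follows from $N_1(N_1-1)=2\mathsf d_0$.

\smallskip

3) Let $Q=1$ and $c\ge2$. Then \eqref{eq:rem} and \eqref{eq:A} yield
$\int aw\Delta^{-1/2}da\le C(1+\delta\sqrt c)$. We restrict this integral and the one in \eqref{eq:C} to
$(1/c,2/c)$, where $0<\Delta\le3$ and $w\ge w(2/c)$. This proves the first line of \eqref{eq:w}. For $a\ge4$ the
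second line follows from \eqref{eq:long} with $b=a/2$, and for $1\le a\le4$ from $w(a)\le w(1)$.
\end{proof}

\section{Trial states}\label{sec:trial}
For the upper bounds we use Slater determinants of the form introduced in \cite{FBCM}, with the coefficients
of \cite{MFB} and a cut-off. Let $\phi_s(z)=\frac2se^{-2|z|^2/s}$. These probability densities have the Fourier
transform $e^{-s|q|^2/2}$, and $\|\phi_s\|_2^2=1/s$. The Coulomb energy of a density $\sigma$ is
\begin{equation}\label{eq:D}
D(\sigma)=\frac1{\sqrt8}\iint\frac{\sigma(z)\sigma(y)}{|z-y|}\,dz\,dy
=\frac1{\sqrt8}\int\frac{|\hat\sigma(q)|^2}{|q|}\,dq
=\int_0^\infty\frac{\|\phi_s*\sigma\|_2^2}{\sqrt{8\pi s}}\,ds .
\end{equation}
We put $\sigma^{(Q)}(z)=Q^2|z|^{2Q-2}(1+|z|^{2Q})^{-2}$ and $D_Q=D(\sigma^{(Q)})$. The Fourier transform of
$\sigma^{(1)}$ is $2|q|K_1(2|q|)$ with the Bessel function $K_1$, and $\int_0^\infty k^2K_1(k)^2dk=3\pi^2/32$.
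Consequently, $D_1=3\pi^2/(64\sqrt2)$ and
\begin{equation}\label{eq:min}
\min_{R>0}\Big(\frac{D_1}R+\frac{g|\log g|}3R^2\Big)=\kappa\,(g|\log g|)^{1/3}.
\end{equation}

\begin{lemma}\label{lem:upper}
As $g\to0^+$ we have $E_1(g)\le\ep_0+(\kappa+o(1))(g|\log g|)^{1/3}$, and $E_Q(g)\le Q\ep_0+C_Qg^{1/3}$ for $Q\ge2$.
\end{lemma}
\begin{proof}
1) Let $R$ be large and $n_0=\lceil R^{2Q+1}\log R\rceil$. For $n\ge0$ we define $\theta_n\in[0,\frac\pi2)$ and
$f_n\in\mathfrak h\otimes\C^2$ by
\[
\tan\theta_n=\frac{R^Q(1-n/n_0)_+}{\sqrt{(n+1)\cdots(n+Q)}},\qquad
f_n=\cos\theta_n\,e_{n+Q}\otimes{\up}+\sin\theta_n\,e_n\otimes{\dn}.
\]
Let $\Psi\in\cD_Q$ be the Slater determinant of the $f_n$, and let $\Pi$ be the projection onto their span. It differs
from $1\otimes|{\up}\ra\la{\up}|$ by a finite matrix. Wick's theorem gives
\[\|\rho_q\Psi\|^2=|\la\rho_q\ra|^2+\|(1-\Pi)T_q\Pi\|_\HS^2.\]
The last terms for $q$ and $-q$ add up to $\|[\Pi,T_q]\|_\HS^2$. By Duhamel's formula this is at most
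$\|[\Pi,q\mathsf a^*-\bar q\mathsf a]\|_\HS^2$, whose angular mean is $2|q|^2\|[\Pi,\mathsf a^*]\|_\HS^2$. Hence,
\[
\la H\ra\le D(\sigma)+\ep_0\big(\|(1-\Pi)\mathsf a^*\Pi\|_\HS^2+\|(1-\Pi)\mathsf a\Pi\|_\HS^2\big),\qquad\sigma=\la\nu_0\ra .
\]
Set $\beta_n=\sqrt{n+1}\sin\theta_n\cos\theta_{n+1}-\sqrt{n+Q+1}\cos\theta_n\sin\theta_{n+1}$. One computes
\begin{gather*}
\|(1-\Pi)\mathsf a^*f_n\|^2=\beta_n^2,\qquad\|(1-\Pi)\mathsf af_0\|^2=Q\cos^2\theta_0,\\
\|(1-\Pi)\mathsf af_{n+1}\|^2=\beta_n^2+Q(\cos^2\theta_{n+1}-\cos^2\theta_n).
\end{gather*}
Moreover, $|\beta_n|\le R^Q/n_0$ and $\beta_n=0$ for $n\ge n_0$. The above bracket thus equals
$Q+2\sum_n\beta_n^2=Q+o(1/R)$.

\smallskip

2) Put $\theta_n=\frac\pi2$ for $n<0$ and $s_n=\sin^2\theta_{n-Q}-\sin^2\theta_n$. We then have
\[\sigma(z)=\sum_{n\ge0}s_ne^{-|z|^2}\frac{|z|^{2n}}{n!},\qquad 0\le s_n\le C_QR^{-2},\]
and $\sum_{n\ge xR^2}s_n\to Q/(1+x^Q)$ as $R\to\infty$. So the densities $R^2\sigma(R\,\cdot)$ are uniformly bounded and
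converge narrowly to $\sigma^{(Q)}$. It follows that $RD(\sigma)\to D_Q$, and therefore
$\la H\ra\le Q\ep_0+(D_Q+o(1))/R$.

For $Q=1$ the number $K=\sum_{n\ge0}\sin^2\theta_n$ is at most $R^2\log(1+n_0R^{-2})=(1+o(1))R^2\log R$, and we take
the minimizer $R$ of \eqref{eq:min}. For $Q\ge2$ we have $K\le R^2\int_0^\infty(1+x^Q)^{-1}dx$, and we take $R=g^{-1/3}$.
\end{proof}

\section{Construction of a sphere-valued mean spin}\label{sec:pen}
From now on $g$ is small, and $Q=1$ unless stated otherwise. We write
\[
E=E_1(g),\qquad\lambda=g^{-1/3},\qquad\ell=\log\lambda .
\]
Lemmas~\ref{lem:bog} and \ref{lem:upper} show that
\begin{equation}\label{eq:apriori}
\la H_g\ra\le E+\lambda^{-1}\qquad\text{implies}\qquad\delta\le\ell\lambda^{-1},\quad K\le\ell\lambda^2 .
\end{equation}
Such a state may be a superposition of skyrmions with many positions and orientations, and then its mean spin
carries little information. We will select one whose averaged mean spin has almost unit length everywhere.

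Let $\tau=(\tau_1,\tau_2,\tau_3)$ be the Pauli matrices and let $d\Gamma$ denote second quantization. Recall that
$\|d\Gamma(B)\|$ is at most the trace norm $\|B\|_{\tr}$. We set
$\mathsf s_n(z)=d\Gamma(|e_n\ra\la e_n|_z\otimes\tau)$ and associate with $\Psi\in\cD_1$ the functions
\[
h=\la\mathsf h_0\ra,\qquad d=\la\mathsf d_0\ra,\qquad\sigma=h-d,\qquad m=\la\mathsf s_0\ra,\qquad
\gamma=\tfrac12(1-\sigma+m\cdot\tau).
\]
Thus $\gamma(z)$ is the $2\times2$ density matrix of the orbital $T_ze_0$, and $0\le\gamma\le1$, $|m|\le1$. With
$\mathbf e=(0,0,1)$, completeness and Lemma~\ref{lem:bog} yield
\begin{equation}\label{eq:hd}
\int d=\int h-1\le C\delta,\qquad\int\gamma_{\dn\dn}=K,\qquad\int(1-m\cdot\mathbf e)=2K+1 .
\end{equation}
For each of these functions and $a>1$ we write $f_a=\phi_{a-1}*f$. The operator
\[
G^a=\sum_{n\ge0}g_n|e_n\ra\la e_n|,\qquad g_n=(1-t)t^n,\quad t=\frac{a-1}{a+1},
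\]
satisfies $\hat G^a(q)=e^{-a|q|^2/2}$ and hence $G^a_z=\int\phi_{a-1}(z-y)\,|e_0\ra\la e_0|_y\,dy$. As a result,
\begin{equation}\label{eq:G}
\sigma_a(z)=\la\rho(G_z^a)\ra,\qquad m_a=\sum_ng_n\la\mathsf s_n\ra,\qquad
\|\sigma_a\|_2^2\le\int\|\rho(G^a_z)\Psi\|^2dz=w(a).
\end{equation}

\begin{lemma}\label{lem:der}
Let $\partial=\frac12(\partial_1-i\partial_2)$. For $a>1$ and unit vectors $\xi,\zeta\in\C^2$ we have
\begin{equation}\label{eq:der}
|\la\xi,\partial\gamma_a\,\zeta\ra|\le\sqrt{h_a\,\la\xi,\gamma_a\xi\ra}+\sqrt{d_a}.
\end{equation}
In particular, $|\nabla m_a|^2\le C(h_a+d_a)$.
\end{lemma}
\begin{proof}
Put $\psi_n^\xi=\sum_s\bar\xi_s\psi_s(T_ze_n)$, so that $\la\xi,\gamma\zeta\ra=\la\psi_0^\zeta\Psi,\psi_0^\xi\Psi\ra$. From
$\partial T_ze_0=T_ze_1+\frac{\bar z}2T_ze_0$ and $\bar\partial T_ze_0=-\frac z2T_ze_0$ we deduce
$\la\xi,\partial\gamma\,\zeta\ra=\la\psi_1^\zeta\Psi,\psi_0^\xi\Psi\ra$. We have
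$\psi_0^\xi=\mathsf h_0\psi_0^\xi+\psi_0^\xi\mathsf d_0$, and $\mathsf h_0$ commutes with $\psi_1^\zeta$. Therefore
\[
|\la\xi,\partial\gamma\,\zeta\ra|\le\|\mathsf h_0\Psi\|\,\|\psi_0^\xi\Psi\|+\|\mathsf d_0\Psi\|
=\sqrt{h\,\la\xi,\gamma\xi\ra}+\sqrt d .
\]
By the Cauchy--Schwarz inequality this estimate is preserved under convolution with $\phi_{a-1}$.
\end{proof}

We next move a part of the charge close to the origin. Let $X_z=\rho(G_z^{\lambda^2})$.

\begin{lemma}\label{lem:loc}
There is a constant $c_0>0$ such that for small $g$ some state in $\cD_1$ satisfies $K\le\ell\lambda^2$ and
\[
\la H_g-\lambda^{9/10}X_0\ra\le E-c_0\ell^{-2}\lambda^{-11/10}.
\]
\end{lemma}
\begin{proof}
1) The operator $H\ge0$ leaves each joint eigenspace of $\cK$ and $\rho(1)$ invariant and is bounded there. So $E$ is the
bottom of the spectrum of $H_g$ on one of these spaces. In it we take a unit vector $\Psi$ for which $\|(H_g-E)\Psi\|$ is
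as small as we please. Splitting the integral at $\lambda^{-2}$ and $1$, we infer from \eqref{eq:w} and \eqref{eq:apriori} that
\[
\int_0^{\lambda^2}\sqrt a\,w(a)\,da\le C\big((K+1)\lambda^{-1}+\lambda+\delta\lambda^2\big)\le C_1\ell\lambda
\]
for a constant $C_1\ge1$. Inequality \eqref{eq:low} with $\sqrt b=2C_1\ell\lambda$ then gives
$b^{3/2}w(\lambda^2)\ge\frac12\sqrt b$, so that
\[
w_0:=w(\lambda^2)\ge C^{-1}\ell^{-2}\lambda^{-2}.
\]
We denote by $\la\cdot\ra_z$ the expectation in the state $X_z\Psi/\|X_z\Psi\|$, and by $\mathbb E$ the mean over $z$ for
the probability measure $w_0^{-1}\|X_z\Psi\|^2dz$.

\smallskip

2) We estimate the mean energy by a double commutator, as in \cite{GMP}. Since $X_z$ commutes with $\cK$, Plancherel's
theorem shows that $w_0\,\mathbb E\la H_g-E\ra_z$ equals
\[
\frac12\int e^{-\lambda^2|p|^2}\la[\rho_{-p},[H,\rho_p]]\ra\,dp
+\re\int e^{-\lambda^2|p|^2}\la\rho_p\Psi,\rho_p(H_g-E)\Psi\ra\,dp .
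\]
The second term is at most $\lambda^{-4}$ by the choice of $\Psi$. We have
$[\rho_p,\rho_q]=-2i\sin(\im p\bar q)\,\rho_{p+q}$. Thus $[\rho_{-p},[\rho_q^*\rho_q,\rho_p]]$ is $4\sin^2(\im p\bar q)$ times a
sum of four terms $\pm\rho_k^*\rho_k$ with $k\in\{q,q\pm p\}$. For these $k$ one has
$|q|e^{-|q|^2}\le Ce^{|p|^2/2}e^{-|k|^2/4}$. The first term is therefore bounded by
$C\lambda^{-4}w(\frac14)\le C\lambda^{-4}$, and we conclude that
\begin{equation}\label{eq:cost}
\mathbb E\la H_g\ra_z\le E+C\ell^2\lambda^{-2}.
\end{equation}

3) Let $Z_z=(\phi_{\lambda^2-1}*\nu_0^2)(z)$. Because of $\nu_0^3=\nu_0$, all vectors $\Psi'$ fulfill
$|\la\Psi,X_z\Psi'\ra|^2\le\la\Psi,Z_z\Psi\ra\la\Psi',Z_z\Psi'\ra$. We take $\Psi'=X_z\Psi$ and use
$\int\la Z_z\ra dz=\int(h+d)\le2$. The Cauchy--Schwarz inequality in $z$ then yields
$w_0^2\le2w_0\,\mathbb E\la Z_z\ra_z$. On the other hand, Lemma~\ref{lem:bog} implies
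\[Z_z-X_z=2(\phi_{\lambda^2-1}*\mathsf d_0)(z)\le C\lambda^{-2}(H-\ep_0)\]
on $\cD_1$. Together with \eqref{eq:cost} we obtain $\mathbb E\la X_z\ra_z\ge\frac12w_0-C\ell\lambda^{-3}\ge\frac13w_0$. Hence,
\[\mathbb E\la H_g-\lambda^{9/10}X_z\ra_z\le E-\tfrac14\lambda^{9/10}w_0.\]
It remains to choose a suitable $z$ and to translate it to the origin.
\end{proof}

We now penalize the distance of $m$ from the sphere. If the averaged spin of an almost minimizer fluctuated, then measuring
it would lower the penalty. This measurement costs little energy since $H$ is invariant under constant rotations of the spin.

\begin{lemma}\label{lem:pen}
Let $b=\lambda^{9/5}$ and $\eta=\lambda^{-1/25}$. For small $g$ there is a state $\Psi\in\cD_1$ with
$\la H_g\ra\le E+\lambda^{-1}$ and
\begin{equation}\label{eq:pen}
\sigma_{\lambda^2}(0)\ge\tfrac12c_0\ell^{-2}\lambda^{-2},\qquad b\,\|\sigma_b\|_\infty\le\eta,\qquad
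\big\|1-|m_b|^2\big\|_\infty\le\eta .
\end{equation}
\end{lemma}
\begin{proof}
1) On $\cD_1$ we consider the functional
\[
\mathcal G(\Psi)=\la H_g-\lambda^{9/10}X_0\ra+\lambda^{-16/5}\int(1-|m|^2)\,dz .
\]
By \eqref{eq:hd}, the integral lies between $0$ and $4K+2$, and $\la X_0\ra\le C\lambda^{-2}(1+\delta)$. In particular,
$\mathcal G$ is bounded from below. Let $a=\lambda^{17/10}$ and choose $\Psi$ with $\mathcal G(\Psi)\le\inf\mathcal G+1/a$.
Lemma~\ref{lem:loc} shows that
\[
\la H_g\ra-\lambda^{9/10}\la X_0\ra\le E-\tfrac12c_0\ell^{-2}\lambda^{-11/10}.
\]
The upper bound for $\la X_0\ra$ first gives $\delta\le1$ and then $\la H_g\ra\le E+\lambda^{-1}$. From $\la H_g\ra\ge E$
we get the first inequality in \eqref{eq:pen}. The second one follows from \eqref{eq:G}, \eqref{eq:w} and
\eqref{eq:apriori}, which yield
\begin{equation}\label{eq:conc}
b\,\|\sigma_b\|_\infty\le b\,\|\phi_{b/2}\|_2\,w(b/2)^{1/2}\le C(b^{-1}+\delta\sqrt b)^{1/2}\le C\ell^{1/2}\lambda^{-1/20}.
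\end{equation}

2) Fix $z_0\in\C$ and $j\in\{1,2,3\}$. Let $B=G^a_{z_0}\otimes\tau_j$ and $M=d\Gamma(B)$. Then $\|B\|\le2/a$,
$\|B\|_{\tr}=2$, $\|M\|\le1$ and $\la M\ra=m_a^j(z_0)$. We define
\[
\chi_\pm=\cos\big(\tfrac12M\mp\tfrac\pi4\big),\qquad p_\pm=\la\chi_\pm^2\ra=\tfrac12\la1\pm\sin M\ra,\qquad
\Psi_\pm=p_\pm^{-1/2}\chi_\pm\Psi .
\]
The states $\Psi_\pm$ belong to $\cD_1$ because $M$ commutes with $\rho(1)$ and $[\cK,M]$ is bounded. Their expectations satisfy
\begin{equation}\label{eq:mix}
\sum_\pm p_\pm\la O\ra_\pm=\frac12\sum_\pm\la e^{\pm iM/2}Oe^{\mp iM/2}\ra .
\end{equation}
To treat $O=H$, observe that
\[
\|[B,T_q]\|_{\tr}=2\,\|G^a-G^a_q\|_{\tr}\le2\,\|\phi_{a-1}-\phi_{a-1}(\cdot-q)\|_1\le C|q|a^{-1/2}.
\]
It follows that $\|[M,\rho_q]\|\le C|q|a^{-1/2}$ and $\|[M,[M,\rho_q]]\|\le C|q|a^{-3/2}$. We expand
$e^{\pm iM/2}\rho_qe^{\mp iM/2}$ by Taylor's formula. The terms linear in $[M,\rho_q]$ cancel in the sum, and so
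\[
\frac12\sum_\pm\|e^{\pm iM/2}\rho_qe^{\mp iM/2}\Psi\|^2\le\|\rho_q\Psi\|^2+C|q|^2a^{-1}+C|q|a^{-3/2}\|\rho_q\Psi\| .
\]
Since $\la H\ra\le C$, integration gives $\sum_\pm p_\pm\la H\ra_\pm\le\la H\ra+C/a$.

If $O$ is the second quantization of a bounded operator $J$, up to a constant, then \eqref{eq:mix} differs from $\la O\ra$ by
at most $\|[B,[B,J]]\|_{\tr}\le C\|J\|/a$. This applies to $\cK$ and $\lambda^{9/10}X_0$ with $\|J\|\le1$. It also applies to
$\int f\cdot\mathsf s_0\,dz$ with $\|J\|\le\|f\|_\infty$, for compactly supported $f:\C\to\R^3$. The function
$\bar m=p_+m_++p_-m_-$ therefore satisfies $\|\bar m-m\|_1\le C/a$. Using
$\sum_\pm p_\pm|m_\pm|^2=|\bar m|^2+p_+p_-|m_+-m_-|^2$, we conclude that
\[
\inf\mathcal G\le\sum_\pm p_\pm\mathcal G(\Psi_\pm)\le\inf\mathcal G+\frac Ca-\lambda^{-16/5}p_+p_-\|m_+-m_-\|_2^2 .
\]
On the other hand,
\[
\frac{\|m_+-m_-\|_2}{\sqrt{a-1}}\ge\la M\ra_+-\la M\ra_-=\frac{\Cov(M,\sin M)}{2p_+p_-}\ge\frac{\cos1}{2p_+p_-}\Var M .
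\]
These two estimates show that $\Var M\le C\lambda^{8/5}a^{-1}=C\lambda^{-1/10}$, uniformly in $z_0$ and $j$.

\smallskip

3) Put $\rho_{ij}=\rho(|e_i\ra\la e_j|_z)$. The anticommutation relations give $\mathsf s_i\cdot\mathsf s_i=3-3\nu_i^2$ and
\[
\mathsf s_i\cdot\mathsf s_j=1-\nu_i\nu_j-\rho_{ij}^*\rho_{ij}-\rho_{ji}^*\rho_{ji}\qquad\text{for }i\ne j .
\]
For $i=j$ the left-hand side exceeds the right-hand side by $2$. We sum with the weights $g_ig_j$ of $G^a$ and use Step~2), obtaining
\[
1-|m_a(z)|^2\le C\lambda^{-1/10}+e(z),\qquad e(z):=\|\rho(G_z^a)\Psi\|^2+2\sum_{i,j}g_ig_j\|\rho_{ij}\Psi\|^2 .
\]
We have $\sum_{i,j}g_ig_j|\la e_i,T_qe_j\ra|^2=\tr(G^aG^a_q)=a^{-1}e^{-|q|^2/a}$. Hence \eqref{eq:plan}, \eqref{eq:w} and
$\delta\sqrt a\le1$ imply
\[
\int e\,dz=w(a)+2a^{-1}w(1/a)\le Ca .
\]
Finally, the Poincar\'e inequality for the Gaussian $\phi_{b-a}$ and Lemma~\ref{lem:der} lead to
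\begin{align*}
1-|m_b|^2&\le\phi_{b-a}*(1-|m_a|^2)+Cb\,\phi_{b-a}*|\nabla m_a|^2\\
&\le C\lambda^{-1/10}+Ca/b+Cb\,(\sigma_b+2d_b).
\end{align*}
Since $b\,d_b\le C\delta$, the right-hand side is at most $C\ell^{1/2}\lambda^{-1/20}\le\eta$ by \eqref{eq:conc}.
\end{proof}

\section{The sharp lower bound}\label{sec:lower}
A map $u:\C\to S^2$ with $\nabla u\in L^2$ has the integer degree $\deg u=\frac14\int u\cdot(\partial_1u\times\partial_2u)\,dz$.
The Belavin--Polyakov map
\[
\Phi(z)=\frac{(2\re z,\,2\im z,\,|z|^2-1)}{1+|z|^2}
\]
has degree $-1$ and satisfies $\frac18|\nabla\Phi|^2=\sigma^{(1)}$. We use the following rigidity theorem, see Theorem~2.4 of
\cite{BMS} and also \cite{HZ}. If $\deg u=-1$, then there are $S\in SO(3)$, $R>0$ and $z_0\in\C$ such that
$U=S\Phi((\cdot-z_0)/R)$ fulfills
\begin{equation}\label{eq:rig}
\int|\nabla(u-U)|^2\,dz\le C\Big(\frac18\int|\nabla u|^2\,dz-1\Big).
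\end{equation}
We apply it to the direction of $m_b$. Both the Coulomb and the Zeeman energy can then be bounded from below in terms of $R$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
1) We take $\Psi$, $b$ and $\eta$ from Lemma~\ref{lem:pen} and set $u=m_b/|m_b|$, so that $|u-m_b|\le\eta$. Let
$P=\frac12(1+u\cdot\tau)$, and let $\xi_\pm$ be unit eigenvectors of $u\cdot\tau$ for the eigenvalues $\pm1$. The functions
$\vartheta_\pm=|\la\xi_\pm,\partial P\,\xi_\mp\ra|^2$ satisfy
\[
\vartheta_++\vartheta_-=\tfrac18|\nabla u|^2,\qquad\vartheta_--\vartheta_+=\tfrac14u\cdot(\partial_1u\times\partial_2u).
\]
Indeed, by rotation invariance it suffices to check this where $u=\mathbf e$, and there
$\vartheta_\pm=\frac14|\partial(u^1\mp iu^2)|^2$. We have $\gamma_b=\frac12(1-\sigma_b-|m_b|)+|m_b|P$. This identity yields
$\la\xi_\pm,\partial\gamma_b\,\xi_\mp\ra=|m_b|\la\xi_\pm,\partial P\,\xi_\mp\ra$ and $\la\xi_-,\gamma_b\xi_-\ra\le\eta$.
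Lemma~\ref{lem:der} now shows
\[
(1-\eta)\sqrt{\vartheta_+}\le\sqrt{h_b}+\sqrt{d_b},\qquad(1-\eta)\sqrt{\vartheta_-}\le\sqrt{\eta h_b}+\sqrt{d_b}.
\]
Because of \eqref{eq:hd} and $\sqrt\delta\le\eta$, we infer
\begin{equation}\label{eq:theta}
\int(\vartheta_+-h_b)_+\,dz+\int\vartheta_-\,dz\le C\eta .
\end{equation}
In particular, $\deg u\in\{0,-1\}$.

\smallskip

2) Suppose that $\deg u=0$. Then $\int|\nabla u|^2dz\le C\eta$. Let $c=\lambda^{2-1/50}$ and $t=\frac{c-1}{c+1}$. The Gaussian
Poincar\'e inequality gives $1-|\phi_{c-b}*u|^2\le C\eta$, and thus $1-|m_c|\le C\eta$ on $\C$. For every unit vector
$\mathbf n$, however, \eqref{eq:int} implies
\[1-\mathbf n\cdot\mathsf s_k\ge\nu_k^2\ge N_k-N_kN_{k+1}.\]
We sum with the weights $(1-t)t^k$ and note that $(1-t)\sum_kt^kN_k(z)=\frac{c-1}2\rho(G_z^c)$. It follows that
\[
1-|m_c|\ge\frac{c-1}2\,\sigma_c-\frac2c\sum_{k\ge1}t^k\la N_kN_{k+1}\ra .
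\]
We integrate against $\phi_{\lambda^2-c}\le C\lambda^{-2}$ and use \eqref{eq:rem} and \eqref{eq:pen}. This yields
\[
C\lambda^{-1/25}\ge\frac{c-1}2\,\sigma_{\lambda^2}(0)-C\lambda^{-2}\delta c^{3/2}
\ge C^{-1}\ell^{-2}\lambda^{-1/50}-C\ell\lambda^{-3/100},
\]
which is false for small $g$. Hence $\deg u=-1$.

\smallskip

3) We now have $\int\vartheta_+\ge1$ and $\int h_b\le1+C\eta$. So \eqref{eq:theta} gives
$\|\frac18|\nabla u|^2-h_b\|_1\le C\eta$, and \eqref{eq:rig} provides a map $U$ with $\|\nabla(u-U)\|_2^2\le C\eta$.
After translating $\Psi$ we may assume that $z_0=0$; the first inequality in \eqref{eq:pen} is no longer needed. We obtain
\begin{equation}\label{eq:profile}
\|R^2h_b(R\,\cdot)-\sigma^{(1)}\|_1+\|R^2\sigma_b(R\,\cdot)-\sigma^{(1)}\|_1\le C\sqrt\eta .
\end{equation}
Integrating over the unit disc and using $|\sigma_b|\le\eta/b$, we see that $b/R^2\le C\eta$. We insert
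$w(a)\ge\|\phi_{a-b}*\sigma_b\|_2^2$ in \eqref{eq:long} and substitute $a=b+R^2s$. The result is
\[
R\,(\delta+b^{-3/2})\ge\int_0^\infty\frac{\|\phi_s*R^2\sigma_b(R\,\cdot)\|_2^2}{\sqrt{8\pi(s+b/R^2)}}\,ds .
\]
Fatou's lemma, \eqref{eq:profile} and \eqref{eq:D} thus imply
\begin{equation}\label{eq:coul}
\delta+b^{-3/2}\ge(1-o(1))\,D_1/R .
\end{equation}
From \eqref{eq:apriori} we further deduce $R\ge C^{-1}\lambda/\ell$ and $K\le C\ell^3R^2$.

\smallskip

4) We turn to the Zeeman energy. Let $f=(\gamma_b)_{\dn\up}=\frac12(m_b^1+im_b^2)$, and let $\alpha(r)$ be the mean of
$\bar zf(z)$ over the circle $|z|=r$. Put $r_0=\ell^3R$. We claim that
\begin{equation}\label{eq:start}
|\alpha(r_*)|\ge(1-o(1))R\qquad\text{for some }r_*\in(r_0,2r_0).
\end{equation}
By Poincar\'e's inequality there is a vector $\mathbf v\in\R^3$ with
\begin{equation}\label{eq:poin}
\int_{|z|<2r_0}|m_b-U-\mathbf v|^2\,dz\le C\eta r_0^2=o(R^2).
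\end{equation}
Restricting to $|z|<R$, we find that $|\Phi+S^{-1}\mathbf v|\to1$ in $L^2$ of the unit disc. This forces $\mathbf v\to0$, as
$\Phi$ maps the disc onto a hemisphere. On the annulus $r_0<|z|<2r_0$ we have $U=S\mathbf e+o(1)$, whereas
$\int|m_b-\mathbf e|^2dz\le4K+2=o(r_0^2)$ by \eqref{eq:hd}. Consequently $S\mathbf e\to\mathbf e$, so that $S$ differs by $o(1)$
from a rotation about $\mathbf e$. Again by \eqref{eq:poin}, the mean of $\bar z\,m_b$ over the annulus is equal to
\[
(1+o(1))\,R\,S(1,-i,0)+O(r_0\sqrt\eta).
\]
The mean of $\bar zf$ therefore has modulus $(1+o(1))R$, and \eqref{eq:start} follows.

\smallskip

5) We propagate \eqref{eq:start} up to the radius $r_1=R\sqrt\lambda/\ell$. Set $n=(\gamma_b)_{\dn\dn}$. Then $\int n=K$, the bounds
$0\le\gamma_b\le1$ give $|f|^2\le n$, and Lemma~\ref{lem:der} yields $|\partial f|\le\sqrt{h_bn}+\sqrt{d_b}$. Moreover,
$\int_{|z|>r_0}h_b\le C\ell^{-6}$ by \eqref{eq:profile}. For $r_*\le r\le r_1$, Stokes' theorem now implies
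\[
|\alpha(r)-\alpha(r_*)|=\Big|\int_{r_*<|z|<r}\partial f\,dz\Big|\le C\ell^{-3}\sqrt K+Cr_1\sqrt\delta\le C\ell^{-1/2}R .
\]
We conclude that
\[
K\ge\int|f|^2\,dz\ge\int_{2r_0}^{r_1}|\alpha(r)|^2\,\frac{2\,dr}r\ge(1-o(1))\,R^2\ell .
\]
Recall that $\ell=\frac13|\log g|$. Combining the last estimate with \eqref{eq:coul} and \eqref{eq:min}, we arrive at
\[
E-\ep_0\ge\delta+gK-\lambda^{-1}\ge(\kappa-o(1))(g|\log g|)^{1/3}-2g^{1/3}.
\]
Assertion (1) now follows from Lemma~\ref{lem:upper}.

\smallskip

6) For a state as in (2) and any fixed $s>0$ we have $E_1(sg)\le\la H_g\ra+(s-1)gK$. By \eqref{eq:law},
\[
(s-1)gK\ge\big(\kappa(s^{1/3}-1)+o(1)\big)(g|\log g|)^{1/3}.
\]
Letting $s$ tend to $1$ from both sides, we obtain (2).

Finally, let $Q\ge2$ and $\Psi\in\cD_Q$. Formulas \eqref{eq:int} and \eqref{eq:sum} give
$\int\la N_kN_{k+1}\ra dz\ge kQ-2K-Q$. For $c=8K+2$, estimate \eqref{eq:rem} thus yields
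\[
C\delta c^{5/2}\ge\frac{c-1}4\big(Q(c-1)-4K\big)\ge\frac{c^2}{32}.
\]
Hence $\la H_g\ra-Q\ep_0\ge C^{-1}(K+1)^{-1/2}+gK\ge C^{-1}g^{1/3}$ for small $g$. Together with Lemma~\ref{lem:upper} this
proves (3). The inequality $E_2(g)<2E_1(g)$ is a consequence of (1) and (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{APFGM} M.~Abolfath, J.~J. Palacios, H.~A. Fertig, S.~M. Girvin, and A.~H. MacDonald, \emph{Critical comparison of
classical field theory and microscopic wave functions for skyrmions in quantum Hall ferromagnets}, Phys. Rev. B \textbf{56} (1997), 6795.

\bibitem{BMS} A.~Bernand-Mantel, C.~B. Muratov, and T.~M. Simon, \emph{A quantitative description of skyrmions in ultrathin
ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\mathbb S^2$}, Arch. Ration. Mech. Anal. \textbf{239} (2021), 219--299.

\bibitem{BH} F.~G. S.~L. Brand\~ao and A.~W. Harrow, \emph{Product-state approximations to quantum states}, Comm. Math. Phys. \textbf{342} (2016), 47--80.

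\bibitem{FL} C.~Fefferman and R.~de~la Llave, \emph{Relativistic stability of matter. I}, Rev. Mat. Iberoamericana \textbf{2} (1986), 119--213.

\bibitem{FBCM} H.~A. Fertig, L.~Brey, R.~C\^ot\'e, and A.~H. MacDonald, \emph{Charged spin-texture excitations and the Hartree--Fock
approximation in the quantum Hall effect}, Phys. Rev. B \textbf{50} (1994), 11018.

\bibitem{GK} Q.~Gao and E.~Khalaf, \emph{Microscopic theory of spin polarons in Chern ferromagnets}, arXiv:2605.05292 (2026).

\bibitem{GMP} S.~M. Girvin, A.~H. MacDonald, and P.~M. Platzman, \emph{Magneto-roton theory of collective excitations in the
fractional quantum Hall effect}, Phys. Rev. B \textbf{33} (1986), 2481.

\bibitem{HZ} J.~Hirsch and K.~Zemas, \emph{A note on a rigidity estimate for degree $\pm1$ conformal maps on $\mathbb S^2$}, arXiv:2103.05390 (2021).

\bibitem{LKS} K.~Lejnell, A.~Karlhede, and S.~L. Sondhi, \emph{Effective-action studies of quantum Hall spin textures}, Phys. Rev. B \textbf{59} (1999), 10183.

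\bibitem{LLKS} D.~Lillieh\"o\"ok, K.~Lejnell, A.~Karlhede, and S.~L. Sondhi, \emph{Quantum Hall skyrmions with higher topological charge},
Phys. Rev. B \textbf{56} (1997), 6805.

\bibitem{MFB} A.~H. MacDonald, H.~A. Fertig, and L.~Brey, \emph{Skyrmions without sigma models in quantum Hall ferromagnets},
Phys. Rev. Lett. \textbf{76} (1996), 2153.

\bibitem{NK} Yu.~V. Nazarov and A.~V. Khaetskii, \emph{Quantum phase transition in skyrmion lattices}, Phys. Rev. Lett. \textbf{80} (1998), 576.

\bibitem{Sh} J.~Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. \textbf{41} (1988), 459--469.

\bibitem{SKKR} S.~L. Sondhi, A.~Karlhede, S.~A. Kivelson, and E.~H. Rezayi, \emph{Skyrmions and the crossover from the integer to
fractional quantum Hall effect at small Zeeman energies}, Phys. Rev. B \textbf{47} (1993), 16419.

\bibitem{Sz} G.~Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc., Providence, RI, 1975.

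\bibitem{Ya} M.~Yamada, \emph{Geometrical study of the pair distribution function in the many-body problem}, Progr. Theoret. Phys. \textbf{25} (1961), 579--594.

\end{thebibliography}

\end{document}
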